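\documentclass[12pt, leqno]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Almost $t$-wise independence of Feistel ciphers with a fixed polynomial round function after a number of rounds linear in $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
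We consider the Feistel cipher on $\F_q^2$ with independent round keys whose round function is a fixed polynomial of degree $d\geq2$ prime to $q$. The Feistel version of MiMC is the case of a power map. We show that, once $q$ exceeds a fixed power of $d$, the least number of rounds making the cipher $\varepsilon$-almost $t$-wise independent is of order $t+\log_q(1/\varepsilon)$, for every $t$ from $2$ to $q^2-2$. Over a large prime field and for $d\geq3$, about $4t$ rounds suffice and about $2t$ are necessary.
\end{abstract}

\section{Introduction}\label{sc1}

Let $\F_q$ be a finite field of characteristic $p$, and let $f\in\F_q[z]$ have degree $d\geq 2$. The Feistel round with key $k\in\F_q$ is the permutation
\begin{equation}\label{eq:round}
R_k(x,y)=(y,\ x+f(y+k))
\end{equation}
of $\F_q^2$. By the $r$-round cipher we mean $R_{k_r}\circ\cdots\circ R_{k_1}$, where the keys $k_1,\ldots,k_r$ are independent and uniform. For example, $p=2$ and $f=z^3$ give the cipher PURE of Jakobsen and Knudsen \cite{JK}, a simplified form of the cipher of Nyberg and Knudsen \cite{NK}. Power maps over binary and prime fields give the Feistel version of MiMC \cite{AGRRT}, with independent round keys. A random permutation is called $\varepsilon$-almost $t$-wise independent if the image of every $t$-tuple of distinct points is within total variation distance $\varepsilon$ of a uniformly random such tuple.

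Liu, Tessaro and Vaikuntanathan \cite{LTV} raised the problem of proving this property for concrete ciphers, in which nothing is random except the round keys. They treated $t=2$ for substitution-permutation networks, including AES and MiMC. This case concerns the propagation of a single difference. For larger $t$, they showed that $t+o(t)$ rounds of a key-alternating cipher suffice for suitable round permutations, but these are found by the probabilistic method, and the problem was left open for concrete ones. Other results for large $t$ use random gates \cite{Go,HMMR}, random S-boxes \cite{LPTV}, or generators of the alternating group designed to give expanders \cite{Ka1,CK}. The alternation of key addition with inversion in a finite field is analyzed in \cite{JLMPTV}, with a number of rounds exceeding the size of the field.

In this paper, we solve the problem for the ciphers \eqref{eq:round} with $p\nmid d$ and $q$ large in terms of $d$. Put $h=2$ if $3\leq d<p$, and $h=3$ otherwise. Our main result, Theorem \ref{tm:main}, states that if $q\geq 36d^{2h}$, then for every $t\leq q^2-2$ the $r$-round cipher is $\varepsilon$-almost $t$-wise independent with
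\begin{equation}\label{eq:main}
\varepsilon=\frac{q^t}{2}\left(\frac{3d^h}{\sqrt q}\right)^{\lfloor r/h\rfloor}.
\end{equation}
The rate of decay in \eqref{eq:main} does not depend on $t$. For $q\geq81d^{4h}$, this determines the required number of rounds up to an absolute constant, for all $t\geq2$ in this range and all $\varepsilon\leq1/2$ (Corollary \ref{cr:rounds}). For fixed $d$ and large $q$ and $t$, the bound is about $h$ times the number of rounds at which there are as many keys as possible outputs.

The argument occupies five sections.

In Section \ref{sc2}, we attach a weight $w$ to a polynomial perturbation of the identity of affine space. It satisfies $w(\gamma\circ\gamma')\leq\max(w(\gamma),w(\gamma'))$, and it is unchanged when a map is applied to $t$ points at once.

In Section \ref{sc3}, we bound the angle between the invariant subspaces of two actions of the additive group in terms of weights. We use a surface defined by a Frobenius equation, on which the weights give the self-intersection numbers of two families of rational curves.

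In Section \ref{sc4}, we express several rounds of the cipher as a product of projections, one for each of a sequence of additive groups $X_i$, and estimate the corresponding weights.

In Section \ref{sc5}, we show that $X_0,\ldots,X_{h+1}$ generate a group containing the alternating group of $\F_q^2$. Here we use a theorem of Li \cite{Li}, which depends on the classification of finite simple groups.

In Section \ref{sc6}, we prove \eqref{eq:main} and the lower bounds, deduce a bound for adaptive attacks, and work out two numerical examples.

We do not remove the factor $h$ between the upper and lower bounds. Our method also needs the inverse of a round to have small degree, so it does not cover the version $x\mapsto(x+k)^3$ of MiMC. As in \cite{LTV}, nothing is claimed about round keys derived from a short master key.

Several ingredients are classical. The use of the Hodge index theorem follows the proof of the Riemann hypothesis for curves by Mattuck and Tate \cite{MT} and Grothendieck \cite{Gr}, and our surface is defined by an equation of Lang's type \cite{La}. Controlling the ramification of such an equation by perturbing the parameter in its coefficients is a technique of Abrashkin \cite{Ab} and Imai \cite{Im}, and $w$ is a counterpart of the valuation on triangular matrices in \cite{Im}. The passage from pairwise angles to a spectral gap is found in \cite{FNW,DJ,EJ,Ka2}.

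The closest earlier work is that of Caprace and Kassabov \cite{CK}. They use pairwise angles to prove property (T) for groups of polynomial automorphisms in at least three variables, and show that these groups have large alternating quotients. Their generating subgroups are chosen so that any two of them generate a nilpotent group. For a given cipher there is no such choice, and Section \ref{sc3} supplies an angle bound that makes no assumption on the group generated by the pair.

\section{Weight on Polynomial Perturbations}\label{sc2}

Let $m\geq 1$, and let $v=(v_1,\ldots,v_m)$ be the coordinates of the affine space $\A^m$ over $\F_q$. Let $s$ and $e$ be two further variables. We regard elements of $\F_q[s,e,v]^m$ as self-maps of $\A^m$ with parameters $s,e$, and compose them in the variable $v$.

\begin{definition}\label{df:weight}
A \emph{perturbation} is an element $\gamma\in\F_q[s,e,v]^m$ with $\gamma\equiv v\pmod e$. Its \emph{weight} $w(\gamma)$ is the least integer $a\geq0$ such that every monomial $s^ie^jv^\nu$ occurring in $\gamma$ satisfies $i\leq aj$.
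\end{definition}

Such an integer exists, because the monomials with $j=0$ have $i=0$.

\begin{lemma}\label{lm:weight}
Let $\gamma$ and $\gamma'$ be perturbations, and let $a\geq 0$ be an integer.
\begin{enumerate}[label=(\roman*)]
\item\label{w1} We have $w(\gamma)\leq a$ if and only if the substitution $s=\sigma^{-1}$, $e=\sigma^ae'$ turns $\gamma$ into an element of $\F_q[\sigma,e',v]^m$. This element is then congruent to $v$ modulo $e'$.
\item\label{w2} We have $w(\gamma\circ\gamma')\leq\max(w(\gamma),w(\gamma'))$.
\item\label{w3} Conjugation by an automorphism of $\A^m$ over $\F_q$ preserves the weight.
\item\label{w4} The perturbation $\gamma\times\cdots\times\gamma$ of $(\A^m)^t$ has weight $w(\gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The substitution sends $s^ie^j$ to $\sigma^{aj-i}e'^j$, and distinct monomials to distinct monomials. This proves \ref{w1}. Maps with coefficients in $\F_q[\sigma,e']$ are closed under composition, which gives \ref{w2} and \ref{w3}. Assertion \ref{w4} is immediate from the definition.
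\end{proof}

For two actions $\alpha,\beta$ of the additive group $\mathbb{G}_a$ on $\A^m$, defined over $\F_q$, we put
\begin{equation}
w(\alpha,\beta)=w(\alpha_{-s}\circ\beta_e\circ\alpha_s).
\end{equation}

\section{On Angles between Invariant Subspaces}\label{sc3}

For a finite set $\Omega$, let $\mathbb{C}^\Omega$ be the Hilbert space with orthonormal basis $\Omega$. We denote a permutation of $\Omega$ and the unitary operator that it induces by the same letter. For orthogonal projections $P$ and $P'$, let $P\wedge P'$ be the orthogonal projection onto the intersection of their images. We write $v^{(q)}=(v_1^q,\ldots,v_m^q)$.

Let $g_s$ be an automorphism of $\A^m$ over the ring $\F_q[s]$, and fix integers
\begin{equation}\label{eq:ab}
a\geq w(g_{s+e}^{-1}\circ g_s),\qquad b\geq w(g_{s+e}\circ g_s^{-1}).
\end{equation}
In the field $\Fbar(s,u)$, put
\begin{equation}
\sigma=s^{-1},\qquad e_1=s^a(u-s),\qquad e_2=s^{qb}(u-s^q).
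\end{equation}
Each of the three planes
\[
B_0=\Spec\Fbar[s,u],\qquad B_1=\Spec\Fbar[\sigma,e_1],\qquad B_2=\Spec\Fbar[\sigma,e_2]
\]
contains $B^*=\Spec\Fbar[s,s^{-1},u]$ as the open set where its first coordinate is nonzero. Let $B$ be obtained by gluing them along $B^*$. Let $\Delta$ be the curve given by $u=s$ in $B_0$ and by $e_1=0$ in $B_1$. Let $\Gamma$ be the curve given by $u=s^q$ in $B_0$ and by $e_2=0$ in $B_2$.

\begin{lemma}\label{lm:base}
The surface $B$ is smooth and separated. The curves $\Delta$ and $\Gamma$ are projective lines, and their normal bundles have degrees $-a$ and $-qb$. They meet exactly at the points $(s,s)\in B_0$ with $s\in\F_q$, and these intersections are transverse.
\end{lemma}
\begin{proof}
Smoothness is clear. For separatedness, we must check that the coordinate rings of any two charts together generate that of $B^*$. This is clear when one of the charts is $B_0$. For $B_1$ and $B_2$, we have $s^q-s=\sigma^ae_1-\sigma^{qb}e_2$. Multiplying by $\sigma^{q-1}$ gives
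\begin{equation}
s=\sigma^{q-2}+\sigma^{q-1}(\sigma^ae_1-\sigma^{qb}e_2).
\end{equation}
Hence $\Fbar[\sigma,e_1,e_2]$ contains $s$, and also $u=s+\sigma^ae_1$.

The function $s$ identifies each of $\Delta$ and $\Gamma$ with $\mathbb{P}^1$. The conormal bundle of $\Delta$ is generated by $u-s$ on $B_0$ and by $e_1$ on $B_1$. Since $u-s=\sigma^ae_1$, it has degree $a$. Likewise, $u-s^q=\sigma^{qb}e_2$ shows that the conormal bundle of $\Gamma$ has degree $qb$. The points at infinity of the two curves lie in the disjoint sets $B_1\setminus B^*$ and $B_2\setminus B^*$. In $B_0$ the intersection is given by $u=s$ and $s^q-s=0$, and the latter equation has simple roots.
\end{proof}

\begin{lemma}\label{lm:cover}
There is a smooth separated surface $Z$ of finite type over $\Fbar$, not necessarily connected, containing projective lines $C_v$ and $D_{v'}$ for $v,v'\in\F_q^m$ with the following properties.
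\begin{enumerate}[label=(\roman*)]
\item The curves $C_v$ are pairwise disjoint, and $C_v^2=-a$.
\item The curves $D_{v'}$ are pairwise disjoint, and $D_{v'}^2=-qb$.
\item We have $C_v\cdot D_{v'}=\#\{s\in\F_q\mid g_s(v)=v'\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\gamma_1=g_u^{-1}\circ g_s$ and $\gamma_2=g_u\circ g_{s^q}^{-1}$. The map $\gamma_1$ is the first perturbation in \eqref{eq:ab} with its parameters replaced by $(\sigma^{-1},\sigma^ae_1)$. The map $\gamma_2$ is the second one with its parameters replaced by $(\sigma^{-q},\sigma^{qb}e_2)$. By Lemma \ref{lm:weight}\ref{w1}, the map $\gamma_i$ has coefficients in $\F_q[\sigma,e_i]$ and is the identity modulo $e_i$. Define closed subschemes $Z_i\subset\A^m\times B_i$ by
\begin{align}
Z_0&:\quad g_u(v^{(q)})=g_s(v),\\
Z_1&:\quad v^{(q)}=\gamma_1(v),\\
Z_2&:\quad \gamma_2(v'^{(q)})=v'.
\end{align}
Over $B^*$, the schemes $Z_0$ and $Z_1$ coincide. Since $g_s$ has coefficients in $\F_q[s]$, we have
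\begin{equation}\label{eq:frob}
g_s(v)^{(q)}=g_{s^q}(v^{(q)}),
\end{equation}
so the change of variables $v'=g_s(v)$ identifies $Z_0$ with $Z_2$ over $B^*$. Gluing gives an affine morphism $Z\to B$ of finite type.

The Jacobian determinant of $g_s$ with respect to $v$ is a unit of $\F_q[s,v]$, hence a nonzero constant. Thus that of $\gamma_1$ is $1$. As $q$-th powers have zero derivative, each of the three systems has invertible Jacobian determinant in the coordinates of $\A^m$. Therefore $Z\to B$ is \'etale, and $Z$ is a smooth separated surface.

For $v\in\F_q^m$, let $C_v$ consist of the points $(v,s,s)\in Z_0$ and $(v,\sigma,0)\in Z_1$. For $v'\in\F_q^m$, let $D_{v'}$ consist of the points $(g_s^{-1}(v'),s,s^q)$, which lie in $Z_0$ by \eqref{eq:frob}, and the points $(v',\sigma,0)\in Z_2$. These are sections of $Z\to B$ over $\Delta$ and $\Gamma$ respectively, and the formulas show that two distinct curves of the same family are disjoint. Since $Z\to B$ is \'etale, they have the same normal bundles as $\Delta$ and $\Gamma$, and $C_v$ is transverse to $D_{v'}$. They meet over the point $(s,s)$, where $s\in\F_q$, exactly when $g_s(v)=v'$. The assertions now follow from Lemma \ref{lm:base}.
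\end{proof}

\begin{proposition}\label{pp:hodge}
Every singular value of the operator $\sum_{s\in\F_q}g_s$ on $\mathbb{C}^{\F_q^m}$ is either equal to $q$ or at most $\sqrt{abq}$.
\end{proposition}
\begin{proof}
The matrix of this operator is $(C_v\cdot D_{v'})_{v',v}$. It describes a $q$-regular bipartite multigraph whose vertices are the curves of Lemma \ref{lm:cover}. It suffices to treat the block $M$ belonging to one connected component of this graph. The largest singular value of $M$ is $q$. We must therefore show that $M$ has at most one singular value greater than $\sqrt{abq}$, counted with multiplicity.

The union of the curves in the component is connected, so it lies in one connected component of $Z$. By Nagata's compactification theorem \cite{Na}, resolution of surface singularities \cite{Lip}, and the projectivity of smooth complete surfaces, this component is an open subset of a smooth projective surface. Our curves are complete, so their intersection numbers there are those of Lemma \ref{lm:cover}. For real vectors $\xi$ and $\xi'$, we get
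\begin{equation}\label{eq:form}
\Big(\sum_v\xi_vC_v+\sum_{v'}\xi'_{v'}D_{v'}\Big)^2=-a\|\xi\|^2-qb\|\xi'\|^2+2\langle M\xi,\xi'\rangle.
\end{equation}
By the Hodge index theorem \cite[V, Theorem 1.9]{Ha}, this quadratic form is not positive definite on any plane. By the singular value decomposition, it is the orthogonal sum of the binary forms $-aX^2-qbY^2+2\kappa XY$, where $\kappa$ runs over the singular values of $M$. Such a form takes a positive value if $\kappa^2>abq$. Hence at most one $\kappa$ satisfies this inequality.
\end{proof}

\begin{corollary}\label{cr:angle}
Let $\alpha,\beta$ be actions of $\mathbb{G}_a$ on $\A^m$ over $\F_q$. Let $P_\alpha=q^{-1}\sum_{s\in\F_q}\alpha_s$ and $P_\beta=q^{-1}\sum_{s\in\F_q}\beta_s$ be the projections onto their invariant subspaces in $\mathbb{C}^{\F_q^m}$. Then
\begin{equation}
\|P_\beta P_\alpha-P_\alpha\wedge P_\beta\|\leq\sqrt{\frac{w(\alpha,\beta)\,w(\beta,\alpha)}{q}}.
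\end{equation}
\end{corollary}
\begin{proof}
Take $g_s=\beta_{-s}\alpha_s$. Then
\[
g_{s+e}^{-1}g_s=\alpha_{-e}(\alpha_{-s}\beta_e\alpha_s),\qquad g_{s+e}g_s^{-1}=\beta_{-e}(\beta_{-s}\alpha_e\beta_s).
\]
The perturbations $\alpha_{-e}$ and $\beta_{-e}$ have weight $0$. By Lemma \ref{lm:weight}\ref{w2}, we may take $a=w(\alpha,\beta)$ and $b=w(\beta,\alpha)$ in \eqref{eq:ab}.

The operator $S=q^{-1}\sum_sg_s$ satisfies $SP_\alpha=P_\beta P_\alpha$ and $S^*P_\beta=P_\alpha P_\beta$, so that $S^*SP_\alpha=P_\alpha P_\beta P_\alpha$. An eigenvector of $P_\alpha P_\beta P_\alpha$ with nonzero eigenvalue is fixed by $P_\alpha$, and is therefore an eigenvector of $S^*S$ with the same eigenvalue. By Proposition \ref{pp:hodge}, this eigenvalue is $1$ or at most $ab/q$. The eigenspace of $P_\alpha P_\beta P_\alpha$ for the eigenvalue $1$ is the image of $\Pi=P_\alpha\wedge P_\beta$. The assertion follows from $(P_\beta P_\alpha-\Pi)^*(P_\beta P_\alpha-\Pi)=P_\alpha P_\beta P_\alpha-\Pi$.
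\end{proof}

We will pass from two projections to several by the following lemma. The first half of its proof is the standard argument of \cite{FNW}.

\begin{lemma}\label{lm:proj}
Let $P_0,\ldots,P_\ell$ be orthogonal projections on a finite-dimensional Hilbert space, and put $\Pi=P_0\wedge\cdots\wedge P_\ell$. Suppose that $\|P_iP_j-P_i\wedge P_j\|\leq c_{ij}=c_{ji}$ for $i\neq j$, and that $\sum_{j\neq i}c_{ij}\leq\eta<1$ for every $i$. Then
\begin{equation}
\|P_\ell\cdots P_1P_0-\Pi\|^2\leq\frac1{1-\eta}\sum_{i=0}^{\ell}\Big(\sum_{j>i}c_{ij}\Big)^2.
\end{equation}
\end{lemma}
\begin{proof}
Put $Q_i=1-P_i$, and fix $i\neq j$. The space is an orthogonal sum of lines and planes stable under $P_i$ and $P_j$, such that on each plane these operators project onto two distinct lines. If $\vartheta$ is the angle between the two lines, then $0\leq\cos\vartheta\leq c_{ij}$. On this plane, $Q_i+Q_j$ has eigenvalues $1\pm\cos\vartheta$, and the commutator of $P_i$ and $P_j$ has norm $\cos\vartheta\sin\vartheta$. On the one-dimensional summands the projections commute. Using $Q_iQ_j+Q_jQ_i=(Q_i+Q_j)^2-(Q_i+Q_j)$, we obtain
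\begin{equation}\label{eq:two}
Q_iQ_j+Q_jQ_i\geq-c_{ij}(Q_i+Q_j),\qquad\|Q_iP_j-P_jQ_i\|\leq c_{ij}.
\end{equation}
Let $H=\sum_iQ_i$. Summing the first inequality over $i<j$ gives $H^2\geq(1-\eta)H$. The kernel of $H$ is the image of $\Pi$, so $H\geq(1-\eta)(1-\Pi)$.

Let $Y=P_\ell\cdots P_0$. Since $Y-\Pi=(1-\Pi)Y$, every vector $\xi$ satisfies
\[
(1-\eta)\|(Y-\Pi)\xi\|^2\leq\langle HY\xi,Y\xi\rangle=\sum_i\|Q_iY\xi\|^2.
\]
In the product $Q_iY$, move $Q_i$ to the right past $P_\ell,\ldots,P_{i+1}$, and use $Q_iP_i=0$. The second inequality of \eqref{eq:two} gives $\|Q_iY\|\leq\sum_{j>i}c_{ij}$, which proves the lemma.
\end{proof}

\section{Feistel Ciphers with Polynomial Round Function}\label{sc4}

For the rest of this paper, let $f\in\F_q[z]$ have degree $d\geq2$ prime to $p$, and define $R_k$ by \eqref{eq:round}. Let $h=2$ if $3\leq d<p$, and $h=3$ otherwise. We assume that
\begin{equation}\label{eq:lambda}
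\lambda:=\frac{3d^h}{\sqrt q}\leq\frac12,\qquad\text{that is,}\qquad q\geq36d^{2h}.
\end{equation}
We will use Weil's bound \cite{We}: if $\chi$ is a nontrivial additive character of $\F_q$ and $\varphi\in\F_q[z]$ has degree $d$, then, since $p\nmid d$,
\begin{equation}\label{eq:weil}
\Big|\sum_{z\in\F_q}\chi(\varphi(z))\Big|\leq(d-1)\sqrt q.
\end{equation}
For $a,b\in\F_q$ and $\varphi\in\F_q[z]$, we write
\begin{gather*}
\tau_{a,b}(x,y)=(x+a,y+b),\\
\theta_\varphi(x,y)=(x+\varphi(y),y),\qquad\theta'_\varphi(x,y)=(x,y+\varphi(x)).
\end{gather*}

\begin{definition}\label{df:X}
Put $\Phi=R_0$. Define $z_i\in\F_q[x,y]$ for $i\in\mathbb{Z}$ by $z_0=x$, $z_1=y$ and
\begin{equation}\label{eq:rec}
z_{i+1}=z_{i-1}+f(z_i).
\end{equation}
Then $\Phi^i=(z_i,z_{i+1})$, so any two consecutive $z_i$ are coordinates on $\A^2$. Let $\alpha^{(i)}$ be the action of $\mathbb{G}_a$ for which $\alpha^{(i)}_s$ fixes $z_i$ and adds $s$ to both $z_{i-1}$ and $z_{i+1}$; that is, $\alpha^{(i)}_s=\Phi^{-i}\tau_{0,s}\Phi^i$. Define groups of permutations of $\F_q^2$ by
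\[
X_i=\{\alpha^{(i)}_s\mid s\in\F_q\},\qquad\TT_i=X_iX_{i+1},\qquad G_n=\langle X_0,X_1,\ldots,X_{n+1}\rangle.
\]
\end{definition}

Note that $\TT_i=\Phi^{-i}\TT_0\Phi^i$ is the group of translations in the coordinates $(z_i,z_{i+1})$.

\begin{lemma}\label{lm:wfeistel}
For $i\neq j$, we have $w(\alpha^{(i)},\alpha^{(j)})\leq d^{|i-j|-1}-1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lm:weight}\ref{w3}, the weight may be computed in any coordinates. The recurrence \eqref{eq:rec} is invariant under shifting the indices, and reversing the indices only replaces $f$ by $-f$. We may thus assume $i=0$ and $j=n>0$.

Give $x,y,s,e$ the degrees $0,0,1,1-d^{n-1}$, and let the degree of a polynomial be the largest degree of its monomials. We must show that both components of $\alpha^{(0)}_{-s}\alpha^{(n)}_e\alpha^{(0)}_s$ have degree at most $0$.

Let $\zeta_l$ be the value of $z_l$ at $\alpha^{(0)}_s(x,y)=(x,y+s)$. By \eqref{eq:rec}, we have $\deg\zeta_l\leq d^{l-1}$ for $l\geq1$. Let $\zeta_l+\delta_l$ be the value of $z_l$ at $\alpha^{(n)}_e\alpha^{(0)}_s(x,y)$. Then $\delta_n=0$, $\delta_{n-1}=e$, and
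\begin{equation}\label{eq:delta}
\delta_{l-1}=\delta_{l+1}-\big(f(\zeta_l+\delta_l)-f(\zeta_l)\big).
\end{equation}
We show by descending induction that $\deg\delta_l\leq1-d^l$ for $0\leq l\leq n$. This holds for $l=n$ and $l=n-1$. Suppose it holds for $l+1$ and $l$, where $l\geq1$. The term in parentheses in \eqref{eq:delta} is $\delta_l$ times a polynomial of total degree at most $d-1$ in $\zeta_l$ and $\delta_l$. Its degree is therefore at most
\[
1-d^l+(d-1)d^{l-1}=1-d^{l-1},
\]
which completes the induction. Finally, $\alpha^{(0)}_{-s}\alpha^{(n)}_e\alpha^{(0)}_s(x,y)=(x+\delta_0,y+\delta_1)$.
\end{proof}

Fix $t\geq1$, and let the permutations of $\F_q^2$ act diagonally on $\HH=\mathbb{C}^{(\F_q^2)^t}$. Put
\begin{equation}
T=\frac1q\sum_{k\in\F_q}R_k,\qquad P_i=\frac1q\sum_{s\in\F_q}\alpha^{(i)}_s,\qquad E=P_1P_0.
\end{equation}
Then $E$ is the projection onto the vectors invariant under all translations. Apply Corollary \ref{cr:angle} to $\A^{2t}$. By Lemma \ref{lm:weight}\ref{w4} and Lemma \ref{lm:wfeistel}, we get a bound independent of $t$:
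\begin{equation}\label{eq:angles}
\|P_iP_j-P_i\wedge P_j\|\leq\frac{d^{|i-j|-1}-1}{\sqrt q}\qquad(i\neq j).
\end{equation}

\begin{lemma}\label{lm:T}
The operator $T$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{T1} It commutes with $E$, and $T^nE=\Phi^nP_{n+1}P_n\cdots P_0$ for $n\geq1$.
\item\label{T2} We have $\|T^2(1-E)\|\leq(d-1)/\sqrt q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) From \eqref{eq:round} we get $R_k\tau_{a,b}=\tau_{b,a}R_{k+b}$, and hence
\begin{equation}\label{eq:swap}
T\tau_{a,b}=\tau_{b,a}T.
\end{equation}
Thus $TE=ET$. Since $R_k=\tau_{-k,0}\Phi\tau_{0,k}$, it follows that $TE=ETE=E\Phi E$. Putting $E_i=\Phi^{-i}E\Phi^i=P_{i+1}P_i$, we obtain
\[
T^nE=(E\Phi)^nE=\Phi^nE_n\cdots E_1E_0=\Phi^nP_{n+1}P_n\cdots P_0.
\]

(ii) For additive characters $\chi,\chi'$ of $\F_q$, let $\HH_{\chi,\chi'}$ be the subspace on which each $\tau_{a,b}$ acts by $\chi(a)\chi'(b)$. By \eqref{eq:swap}, $T$ maps $\HH_{\chi,\chi'}$ into $\HH_{\chi',\chi}$. The image of $1-E$ is the orthogonal sum of these subspaces for $(\chi,\chi')\neq(1,1)$, and $\|T\|\leq1$. It therefore suffices to show that $T$ has norm at most $(d-1)/\sqrt q$ on $\HH_\chi=\bigoplus_{\chi'}\HH_{\chi,\chi'}$ when $\chi\neq1$.

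The round $R_k$ is $\theta_{f(z+k)}$ followed by the exchange of the two coordinates. The maps $\theta_\varphi$ with $\deg\varphi\leq d$ form an abelian group containing the $\tau_{a,0}$. Hence $\HH_\chi$ is an orthogonal sum of eigenspaces for this group, with characters
\[
\varphi=\sum_{i=0}^d\varphi_iz^i\ \longmapsto\ \chi(\varphi_0+c_1\varphi_1+\cdots+c_d\varphi_d)\qquad(c_i\in\F_q).
\]
For $\varphi=f(z+k)$, we have $\varphi_0=f(k)$, and the other coefficients have degree less than $d$ in $k$. By \eqref{eq:weil}, every eigenvalue of $q^{-1}\sum_k\theta_{f(z+k)}$ on $\HH_\chi$ has absolute value at most $(d-1)/\sqrt q$.
\end{proof}

\begin{proposition}\label{pp:gap}
Let $\HH'\subset\HH$ be a subspace stable under all permutations of $\F_q^2$ and containing no nonzero $G_h$-invariant vector. Then $T^h$ has norm at most $\lambda$ on $\HH'$.
\end{proposition}
\begin{proof}
By Lemma \ref{lm:T}\ref{T1}, the operator $T^h$ preserves the orthogonal summands $E\HH'$ and $(1-E)\HH'$. On the second one, the bound follows from Lemma \ref{lm:T}\ref{T2}, as $h\geq2$.

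For the first one, we apply Lemma \ref{lm:proj} with $\ell=h+1$, taking $c_{ij}$ to be the right-hand side of \eqref{eq:angles}. Put
\[
\eta_n=\sum_{l=1}^n\frac{d^{l-1}-1}{\sqrt q}\leq\frac{2d^{n-1}}{\sqrt q}.
\]
The terms of this sum increase with $l$. Therefore $\sum_{j\neq i}c_{ij}=\eta_i+\eta_{\ell-i}\leq\eta_\ell$, and $\eta_\ell\leq2\lambda/3\leq1/3$. The projection $\Pi$ onto the $G_h$-invariant vectors vanishes on $\HH'$. On $\HH'$ we thus have
\[
\|P_{h+1}\cdots P_0\|^2\leq\frac32\sum_{n=1}^{h+1}\eta_n^2\leq\frac32\cdot\frac43\cdot\frac{4d^{2h}}{q}\leq\lambda^2.
\]
We conclude by Lemma \ref{lm:T}\ref{T1}.
\end{proof}

\section{Determination of the Group $G_h$}\label{sc5}

We keep the assumptions of Section \ref{sc4}; in particular $q\geq36d^4$. In this section, we will show that $G_h$ contains the alternating group. We need the following part of Li's classification.

\begin{lemma}[{\cite[Theorem 1.1]{Li}}]\label{lm:Li}
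Let $G$ be a primitive permutation group of degree $n>23$ containing a regular abelian subgroup that is not cyclic. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item\label{La} $G$ has a regular abelian normal subgroup.
\item\label{Lb} $n=n_0^l$ with $l\geq2$, and $G$ is contained in $S_{n_0}\wr S_l$ in its product action.
\item\label{Lc} $G$ contains the alternating group $A_n$.
\end{enumerate}
\end{lemma}

For $b\in\F_q$ and $\varphi\in\F_q[z]$, put $\partial_b\varphi(z)=\varphi(z+b)-\varphi(z)$. Since $p\nmid d$, the polynomial $\partial_bf$ has degree exactly $d-1\geq1$ when $b\neq0$. Let $W$ be the additive group generated by the $\partial_sf$ for $s\in\F_q$. It is stable under every $\partial_b$, because $\partial_b\partial_s=\partial_{b+s}-\partial_b-\partial_s$.

In the coordinates $(z_i,z_{i+1})$, the recurrence \eqref{eq:rec} gives
\begin{equation}\label{eq:four}
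\alpha^{(i-1)}_s=\tau_{s,0}\theta'_{\partial_sf},\quad
\alpha^{(i)}_s=\tau_{0,s},\quad
\alpha^{(i+1)}_s=\tau_{s,0},\quad
\alpha^{(i+2)}_s=\tau_{0,s}\theta_{-\partial_sf}.
\end{equation}
In these coordinates, $\langle X_{i-1},\ldots,X_{i+2}\rangle$ is therefore generated by the translations and the maps $\theta_\varphi,\theta'_\varphi$ with $\varphi\in W$. This description is symmetric in the two coordinates. For $i=1$, it describes $G_2$.

\begin{lemma}\label{lm:prim}
The group $G_2$ has the following properties, and hence so does $G_h$.
\begin{enumerate}[label=(\roman*)]
\item\label{p1} Every orbit of the stabilizer of a point, other than the point itself, has more than $2q$ elements.
\item\label{p2} It is primitive.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the coordinates $(z_1,z_2)$. For $b\neq0$, let $U_b\subset\F_q$ be the additive group generated by the elements
\[
\partial_sf(b)-\partial_sf(0)=\partial_bf(s)-\partial_bf(0)\qquad(s\in\F_q).
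\]
Since $\partial_bf$ has degree $d-1$, we have $|U_b|\geq q/(d-1)$. The stabilizer of the origin contains $\theta_{\varphi-\varphi(0)}$ and $\theta'_{\varphi-\varphi(0)}$ for all $\varphi\in W$. Hence the orbit of $(a,b)$ under this stabilizer contains $(a+U_b)\times\{b\}$ if $b\neq0$, and $\{a\}\times(b+U_a)$ if $a\neq0$.

(i) Applying these two facts in succession, we find that the orbit of a nonzero point has at least $\left(\frac q{d-1}-1\right)\frac q{d-1}>2q$ elements.

(ii) We first show that for any subgroup $U\subset\F_q$ with $|U|>(d-1)^2$,
\begin{equation}\label{eq:span}
\sum_{b\in U\setminus\{0\}}U_b=\F_q.
\end{equation}
Otherwise some character $\chi\neq1$ is trivial on all these $U_b$. The function $\chi\circ f$ is then multiplied by a constant under translation by each $b\in U$. Its Fourier transform is thus supported on the $q/|U|$ characters extending a certain character of $U$. Parseval's identity and \eqref{eq:weil} give $q^2\leq(q/|U|)(d-1)^2q$, a contradiction.

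Now let $V\neq\{0\}$ be a block of imprimitivity containing the origin. As $G_2$ contains the translations, $V$ is a subgroup of $\F_q^2$. It is also stable under the stabilizer of the origin. By symmetry, we may assume that it contains a point $(a,b)$ with $b\neq0$. Then it contains $U_b\times\{0\}$. Since $|U_b|>(d-1)^2$, it contains $\{0\}\times\F_q$ by \eqref{eq:span}. A second application of \eqref{eq:span} shows that it contains $\F_q\times\{0\}$. Hence $V=\F_q^2$.
\end{proof}

\begin{lemma}\label{lm:nonaffine}
The group $G_h$ has no regular abelian normal subgroup.
\end{lemma}
\begin{proof}
Suppose that $N$ is such a subgroup. It has order $q^2$.

\smallskip\noindent
\emph{Case $h=2$.} Here $3\leq d<p$. For $1\leq n\leq d$, the coefficient of $z^{d-n}$ in $\partial_{s_1}\cdots\partial_{s_n}f$ is a fixed nonzero multiple of $s_1\cdots s_n$, and the higher coefficients vanish. Hence $W$ contains every polynomial of degree less than $d$. In particular, $G_2$ contains $\theta_{z^2-z}$, which has exactly $2q$ fixed points. On the other hand, if an element of $G_2$ has a fixed point, then its fixed points are in bijection with its centralizer in $N$. Their number is thus a power of $p$. This is a contradiction, as $p$ is odd.

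\smallskip\noindent
\emph{Case $h=3$.} Let $i\in\{1,2\}$, and use the coordinates $(z_i,z_{i+1})$. By \eqref{eq:four}, the group $G_3$ contains the translations and all $\theta_\varphi,\theta'_\varphi$ with $\varphi\in W$.

The $p$-group $\TT_i$ acts on $N$ by conjugation, so it centralizes a nontrivial element of $N$. A transitive abelian group is its own centralizer in the symmetric group. Hence $N$ contains a nontrivial translation $\tau_{a,b}$. Suppose that $b\neq0$. We have
\[
\tau_{a,b}^{-1}\theta_\varphi\tau_{a,b}\theta_\varphi^{-1}=\theta_{\partial_b\varphi},
\]
and the same identity holds for every translation. Since $N$ is normal, it contains $\theta_\varphi$ for all $\varphi=\partial_{s_1}\cdots\partial_{s_n}\partial_bf$ with $n\geq1$. Among the polynomials $\partial_{s_1}\cdots\partial_{s_n}\partial_bf$ with $n\geq0$, choose a nonconstant one $\psi$ of least degree. For every $s\in\F_q$, the polynomial $\partial_s\psi$ is the constant $\psi(s)-\psi(0)$. Thus $N$ contains the translations $\tau_{\psi(s)-\psi(0),0}$, of which there are at least $q/(d-1)$.

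The same argument applies with the coordinates exchanged. Using it twice, in the appropriate order, we find that $N\cap X_i$ and $N\cap X_{i+1}$ both have at least $q/(d-1)$ elements.

In particular, this holds for $N\cap X_1$ and $N\cap X_3$. Take $\alpha^{(1)}_b\in N$ with $b\neq0$. By \eqref{eq:four}, if $\alpha^{(3)}_s$ commutes with $\alpha^{(1)}_b$, then $\partial_b\partial_sf$ vanishes on $\F_q$, and so $\partial_bf(s)=\partial_bf(0)$. This leaves at most $d-1$ values of $s$. Since $N$ is abelian, we get $q/(d-1)\leq d-1$, a contradiction.
\end{proof}

\begin{proposition}\label{pp:alt}
The group $G_h$ contains the alternating group of $\F_q^2$.
\end{proposition}
\begin{proof}
The group $G_h$ is primitive by Lemma \ref{lm:prim}\ref{p2}, and contains the regular noncyclic abelian group $\TT_0$. So Lemma \ref{lm:Li} applies. Case \ref{La} is excluded by Lemma \ref{lm:nonaffine}. In case \ref{Lb}, the stabilizer of a point preserves the set of $l(n_0-1)$ points that differ from it in exactly one of the $l$ factors. Bernoulli's inequality gives $q=n_0^{l/2}\geq1+l(n_0-1)/2$, so this set has fewer than $2q$ elements. This contradicts Lemma \ref{lm:prim}\ref{p1}.
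\end{proof}

\section{The Number of Rounds}\label{sc6}

Let $\Omega_t$ be the set of $t$-tuples of distinct points of $\F_q^2$. For $\mathbf{x},\mathbf{y}\in\Omega_t$, let $\mu_{r,\mathbf{x}}(\mathbf{y})$ be the probability that the $r$-round cipher maps $\mathbf{x}$ to $\mathbf{y}$.

\begin{theorem}\label{tm:main}
Let $\F_q$ have characteristic $p$, and let $f\in\F_q[z]$ have degree $d\geq2$ prime to $p$. Let $h=2$ if $3\leq d<p$, and $h=3$ otherwise. Suppose that $q\geq36d^{2h}$, and put $\lambda=3d^h/\sqrt q$. Then for all $1\leq t\leq q^2-2$, $r\geq0$ and $\mathbf{x}\in\Omega_t$, we have
\begin{equation}\label{eq:l2}
\Bigg(\sum_{\mathbf{y}\in\Omega_t}\Big(\mu_{r,\mathbf{x}}(\mathbf{y})-\frac1{|\Omega_t|}\Big)^2\Bigg)^{1/2}\leq\lambda^{\lfloor r/h\rfloor}.
\end{equation}
In particular, the $r$-round cipher is $\varepsilon$-almost $t$-wise independent with $\varepsilon=\frac12q^t\lambda^{\lfloor r/h\rfloor}$.
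\end{theorem}
\begin{proof}
Let $\HH'\subset\HH$ consist of the vectors supported on $\Omega_t$ whose coordinates sum to zero. It is stable under all permutations of $\F_q^2$. Since $t\leq q^2-2$, Proposition \ref{pp:alt} shows that $G_h$ is transitive on $\Omega_t$, so $\HH'$ contains no nonzero $G_h$-invariant vector.

Let $\nu$ be the uniform distribution on $\Omega_t$. The vector $\mu_{0,\mathbf{x}}-\nu$ lies in $\HH'$ and has norm at most $1$, and
\[
\mu_{r,\mathbf{x}}-\nu=T^r(\mu_{0,\mathbf{x}}-\nu).
\]
Now \eqref{eq:l2} follows from Proposition \ref{pp:gap} and $\|T\|\leq1$. The last assertion follows from the Cauchy--Schwarz inequality and $|\Omega_t|\leq q^{2t}$.
\end{proof}

We keep the assumptions of the theorem. Let $r(t,\varepsilon)$ be the least $r$ for which the $r$-round cipher is $\varepsilon$-almost $t$-wise independent.

\begin{corollary}\label{cr:rounds}
Let $2\leq t\leq q^2-2$ and $0<\varepsilon\leq1/2$, and put $L=\log_q(1/\varepsilon)$. Then
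\begin{equation}\label{eq:rounds}
\max\big((2-\log_q3)t,\ L\big)-\log_q2\ \leq\ r(t,\varepsilon)\ \leq\ h\left\lceil\frac{t+L}{\log_q(1/\lambda)}\right\rceil.
\end{equation}
If $q\geq81d^{4h}$, then $r(t,\varepsilon)/(t+L)$ lies between two positive absolute constants.
\end{corollary}
\begin{proof}
The upper bound follows from Theorem \ref{tm:main}. For the lower bounds, let $r=r(t,\varepsilon)$. The support of $\mu_{r,\mathbf{x}}$ has at most $q^r$ elements, so $q^r\geq|\Omega_t|/2$. The geometric mean of the $t$ largest of the numbers $1,\ldots,q^2$ is at least $((q^2)!)^{1/q^2}\geq q^2/3$. Hence $|\Omega_t|\geq(q^2/3)^t$, which gives the first lower bound.

The cipher is also $\varepsilon$-almost $2$-wise independent. All its probabilities are multiples of $q^{-r}$, and $|\Omega_2|=q^2(q^2-1)$ does not divide $q^r$. Each probability therefore differs from $1/|\Omega_2|$ by at least $q^{-r}/|\Omega_2|$. Thus $\varepsilon\geq q^{-r}/2$, which gives the second lower bound.

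Finally, $q\geq81d^{4h}$ is equivalent to $\log_q(1/\lambda)\geq1/4$.
\end{proof}

For fixed $d$ and $q\to\infty$, the upper bound in \eqref{eq:rounds} is at most $(2h+o(1))(t+L)+h$, uniformly in $t$ and $\varepsilon$. Adaptive attacks are handled by the usual comparison of transcripts \cite{Pa}.

\begin{corollary}\label{cr:adaptive}
Let $t\leq q^2-2$. Any algorithm that makes at most $t$ adaptive queries to a permutation and its inverse distinguishes the $r$-round cipher from a uniformly random permutation with advantage at most $q^{2t}\lambda^{\lfloor r/h\rfloor}$.
\end{corollary}
\begin{proof}
We may assume that the algorithm is deterministic and makes exactly $t$ queries, none of which repeats a known input-output pair. Each possible transcript determines $\mathbf{x},\mathbf{y}\in\Omega_t$, and occurs exactly when the permutation maps $\mathbf{x}$ to $\mathbf{y}$. Its probabilities in the two cases are $\mu_{r,\mathbf{x}}(\mathbf{y})$ and $1/|\Omega_t|$, which differ by at most $\lambda^{\lfloor r/h\rfloor}$ by \eqref{eq:l2}. There are $|\Omega_t|\leq q^{2t}$ possible transcripts.
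\end{proof}

\begin{remark}
The range of $t$ cannot be enlarged. Translations are even permutations, so all the $R_k$ have the same sign, and the images of $q^2-2$ points determine the other two. The hypothesis $p\nmid d$ cannot simply be dropped either. If $f$ is a polynomial in $z^p-z$, then $R_k\tau_{a,b}=\tau_{b,a}R_k$ for $a,b\in\F_p$, and the cipher never approaches $2$-wise independence.
\end{remark}

\begin{example}
Let $q$ be a prime with $2^{253}<q<2^{254}$, and take $f=z^5$ and $r=220$. Then $h=2$ and $\lambda=75/\sqrt q<2^{-120}$, so $\lambda^{110}<2^{-13200}$. By Theorem \ref{tm:main}, the cipher is $2^{-246}$-almost $51$-wise independent. By Corollary \ref{cr:adaptive}, an attack with $25$ adaptive queries has advantage less than $2^{-500}$. By Corollary \ref{cr:rounds}, the cipher is not $\frac12$-almost $111$-wise independent.
\end{example}

\begin{example}
Let $q=2^{129}$, and take $f=z^3$ and $r=164=2\lceil\log_3q\rceil$, the number of rounds that \cite{AGRRT} prescribes for the Feistel version of MiMC. Then $h=3$ and $\lambda=81/\sqrt q<2^{-58}$, so $\lambda^{54}<2^{-3132}$. Since $q^{23}=2^{2967}$, the cipher is $2^{-165}$-almost $23$-wise independent.
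\end{example}

\end{document}
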